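# Totally geodesic surfaces in hyperbolic 3-manifolds of bounded volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number and total area of the immersed totally geodesic surfaces in a non-arithmetic hyperbolic 3-orbifold are bounded in terms of its volume alone. We deduce that all but finitely many Dehn fillings of a cusp contain the same totally geodesic surfaces. This proves Reid's conjecture on twist knots with at most finitely many exceptions. We also give an algorithm that lists all totally geodesic surfaces in a non-arithmetic hyperbolic 3-orbifold.

## 1. Introduction

A *hyperbolic 3-orbifold* is $M=\Gamma\backslash\mathbb H^3$, with $\Gamma$ a lattice in $G=\mathrm{PSL}_2(\mathbb C)$. A *geodesic surface* in $M$ is the $\Gamma$-orbit of a plane $P\subset\mathbb H^3$ whose quotient by its stabilizer $\Gamma_P$ has finite area. It need not be embedded, compact or orientable. Let $\mathcal A(M)\in[0,\infty]$ be the total area of all geodesic surfaces. Each has area at least $\pi/42$, so a bound on $\mathcal A(M)$ also bounds their number.

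**Known results.** Bader, Fisher, Miller and Stover [BFMS], and Margulis and Mohammadi [MM] in the closed case, proved that $\mathcal A(M)<\infty$ when $M$ is non-arithmetic. Their proofs give no bound. In dimension at least four, a bound in terms of volume follows from Wang's finiteness theorem. That theorem fails in dimension three, because of Dehn filling.

For hybrid 3-manifolds, Lindenstrauss and Mohammadi [LM] gave a bound depending on the volume, the injectivity radius, the spectral gap and the gluing surface. Exact counts have relied on special properties of the trace field. Calegari [Ca] obtained non-existence results in this way. Reid conjectured that each non-arithmetic hyperbolic twist knot complement contains exactly one geodesic surface. Le and Palmer [LP] proved this when the number of half-twists is an odd prime, or is odd and at most $99$. Basilio, Lee and Malionek [BLM] gave an algorithm that finds closed *embedded* geodesic surfaces.

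For complex submanifolds of ball quotients, Hodge theory gives more. Hu and Zhang [HZ] proved a bound linear in the volume, and Baldi and Urbanik [BU] gave an algorithm for explicit monodromy groups. These methods use the complex structure.

**New results.**

**Theorem A.** *For every $V$ there is $A(V)<\infty$ such that every non-arithmetic hyperbolic 3-orbifold $M$ of volume at most $V$ satisfies $\mathcal A(M)\le A(V)$.*

Now let $M$ be a manifold with a chosen cusp. Thurston's deformation $\varphi_u:\Gamma\to G$, defined for $u\in\mathbb C$ near $0$, opens this cusp and keeps the others complete. Call a geodesic surface *persistent* if $\varphi_u|_{\Gamma_P}$ is conjugate to the inclusion for all $u$.

**Theorem B.** *$M$ has finitely many persistent surfaces. For all but finitely many slopes $p/q$, the geodesic surfaces of the filling $M(p/q)$ correspond bijectively and isometrically to the persistent surfaces of $M$.*

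Here $M$ may be arithmetic, and nothing is assumed about trace fields.

**Corollary C.**

1. *All but finitely many fillings of one cusp of the Whitehead link complement contain exactly one geodesic surface. In particular, Reid's conjecture holds for all but finitely many twist knots.*
2. *All but finitely many surgeries on any given hyperbolic two-bridge knot contain no geodesic surface.*
3. *If a cusped manifold contains no geodesic surface, then neither does any sufficiently long filling of any set of its cusps.*

**Theorem D.** *There is an algorithm that lists all geodesic surfaces in a non-arithmetic hyperbolic 3-orbifold, given a Dirichlet polyhedron and its face pairings with algebraic coordinates.*

The proofs do not make $A(V)$ or the finite exceptional sets explicit.

**Method.** If Theorem A fails, it fails along a sequence of Dehn fillings $M_n$ of one orbifold $M$. There is no immediate contradiction, since $M$ can be arithmetic. We show that the surfaces of $M_n$ equidistribute in $M$ (§2). They also impose an inequality at every place of the field of definition of $M_n$ (§3). This inequality survives passage to a limit over a valued field that need not be locally compact, and we prove a rigidity theorem over such fields (§4). Breuillard's height gap theorem lets us choose places whose limit contradicts that theorem (§5).

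Reducing to a circle-preserving boundary map is an idea of [MM], and the use of an invariant vector comes from [BFMS]. Section 2 adapts the linearization technique of Dani and Margulis [DaM]. The height gap was applied to lattices in [FHR], and unlikely intersections were applied to Dehn filling by Jeon [Je].

## 2. Equidistribution in a varying orbifold

We use the hyperboloid model $\mathbb H^3\subset\mathbb R^{3,1}$, and write $|\cdot|$ for the standard Euclidean norm. The group $H=\mathrm{PSL}_2(\mathbb R)$ is the stabilizer of the unit normal $\mathbf e$ of a plane through the base point $o$. So $G/H$ is the set of unit spacelike vectors. Let $a_t,u_s,k_\theta\in H$ be the geodesic flow, the horocycle flow, and rotation by $\theta$ about $o$. They act on the right on $X=\Gamma\backslash G$. Let $m$ be the Haar probability measure on $X$. The lift to $G$ of a measure $\mu$ on $X$ is written $\tilde\mu$.

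Take a finite nonempty set of geodesic surfaces, of total area $A$. The unit normals of its planes, with both signs, form a closed discrete $\Gamma$-invariant set $\mathcal Q\subset G/H$. Its *surface measure* is the $H$-invariant probability measure $\mu$ on $X$ given by
$$\tilde\mu=\frac1{2A}\sum_{q\in\mathcal Q}\mathrm{Haar}_q .$$
Here $\mathrm{Haar}_q$ is Haar measure on the coset $q$, normalized to project to area on the corresponding plane.

### Thin parts

For $x=go$ and $\gamma\in G$, let $|\gamma|_x$ be the Frobenius distance from $g^{-1}\gamma g$ to $\{\pm I\}$. Then
$$|\gamma|_x^2=2\cosh d(x,\gamma x)-2|\operatorname{Re}\operatorname{tr}\gamma|+2,\qquad |\gamma|_y\le e^{d(x,y)}|\gamma|_x .$$
Call $x$ *$\varepsilon$-thin* if $|\gamma|_x<\varepsilon$ for some $\gamma\in\Gamma\setminus\{1\}$, and *$\varepsilon$-thick* otherwise. Let $X_\varepsilon\subset X$ be the set of frames over thick points.

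We always take $\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ is an absolute constant from the Zassenhaus lemma. Nontrivial elements of $\Gamma$ with $|\gamma|_x<\varepsilon_0$ then have the same fixed set on $S^2$. So the thin part of $\mathbb H^3$ is a locally finite disjoint union of open tubes and horoballs. Its complement is connected, and the injectivity radius of $X$ is bounded below on $X_\varepsilon$. Hence the diameter of $X_\varepsilon$ is bounded in terms of $\varepsilon$ and $\operatorname{vol}M$.

In the next lemma, $C$ denotes absolute constants. We use the Remez inequality: for a polynomial $p$ of degree at most $4$ and a bounded interval $I$,
$$|\{s\in I:|p(s)|<\delta\sup\nolimits_I|p|\}|\le C\delta^{1/4}|I| .$$

**Lemma 2.1.** *Let $\mu$ be an $H$-invariant probability measure on $X$.*

*(a) $\mu(X\setminus X_\varepsilon)\le C\varepsilon^{1/2}$.*

*(b) For a closed discrete $\Gamma$-invariant set $\mathcal Q\subset G/H$, put $N_\delta(\Gamma g)=\#\{q\in\mathcal Q:0<|g^{-1}q-\mathbf e|<\delta\}$. There is an absolute $c_0\in(0,1)$ such that, for $0<\delta<1$,*
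$$\int_{X_\varepsilon}N_\delta\,d\mu\le C\delta^{1/2}\int_{X_{c_0\varepsilon}}N_1\,d\mu .$$

*Proof.* We first prove the following.

(∗) If a bounded segment of a horocycle $s\mapsto gu_so$ contains an $\varepsilon$-thick point, then the proportion of its points that are $\varepsilon'$-thin is at most $C(\varepsilon'/\varepsilon)^{1/2}$.

Write each component $T$ of the $\varepsilon$-thin part as $\{\psi_T<1\}$. For a tube of radius $R$, take $\psi_T=\cosh^2d(\cdot,\text{axis})/\cosh^2R$. For a horoball, take $\psi_T=e^{-2\,\text{depth}}$. Both are quadratic forms on $\mathbb R^{3,1}$, so $\psi_T(gu_so)$ is a polynomial of degree at most $4$ in $s$. It has supremum $1$ on each maximal subinterval of the segment spent in $T$. An $\varepsilon'$-thin point has depth at least $\log(\varepsilon/\varepsilon')$ in $T$, so $\psi_T\le4(\varepsilon'/\varepsilon)^2$ there. The Remez inequality gives (∗).

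(a) A complete horocycle with no $\varepsilon_0$-thick point lies in a horoball $T$ with the same centre. There are countably many $T$, so this is a null condition on each $H$-orbit. Apply (∗) to $s\in[-L,L]$, integrate against $\mu$, and let $L\to\infty$.

(b) Give $\Gamma\backslash(G\times\mathcal Q)$ the $H$-invariant measure induced by $\mu$ and counting measure. Put $p(g,q)=|g^{-1}q-\mathbf e|^2$ and $Z=\{0<p<1\}$. Along a $u_s$-orbit, $p$ is a polynomial of degree at most $4$. It is unbounded unless $g^{-1}q$ is fixed by every $u_s$. Since $g^{-1}q\ne\pm\mathbf e$ on $Z$, this is again a null condition on each $H$-orbit. The set $\{p=0\}$ is $H$-invariant. So, up to a null set, $Z$ is partitioned into bounded orbit segments $I$ on which $\sup p=1$.

Let $E\subset Z$ be the set where $\Gamma g\in X_\varepsilon$ and $p<\delta^2$. Let $E'\subset Z$ be the set where $\Gamma g\in X_{c_0\varepsilon}$. If $I$ meets $E$, then (∗) gives $|I\cap E'|\ge|I|/2$ for suitable $c_0$. The Remez inequality therefore gives $|I\cap E|\le C\delta^{1/2}|I\cap E'|$ for every $I$. By invariance and Fubini's theorem, the measure of $E$ equals $\int_Z|I(z)\cap E|/|I(z)|\,dz$, where $I(z)$ is the segment through $z$. The same holds for $E'$, and (b) follows. ∎

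### Convergent sequences

For lattices $\Gamma_n$ of bounded covolume and a lattice $\Gamma$, write $\Gamma_n\to\Gamma$ if there are surjective homomorphisms $\varphi_n:\Gamma\to\Gamma_n$ such that:

- $\varphi_n(\gamma)\to\gamma$ for each $\gamma\in\Gamma$;
- for each compact $\Omega\subset G$ there is a finite $E\subset\Gamma$ with $\Gamma_n\cap\Omega\subset\varphi_n(E)$ for all large $n$.

We use Jørgensen–Thurston theory ([Th], and [DuM] for orbifolds). Fillings of $\Gamma\backslash\mathbb H^3$ along slopes tending to infinity converge to $\Gamma$ in this sense. Conversely, after conjugation, every sequence of pairwise non-conjugate lattices of bounded covolume has a subsequence of this form. Looking at a filled cusp and passing to a further subsequence, we get:

$$\text{some parabolic }\varpi\in\Gamma\text{ has }\operatorname{tr}^2\varphi_n(\varpi)\ne4\text{ for all }n.\tag{1}$$

Suppose $\Gamma_n\to\Gamma$. For $0\le\beta\in C_c(G)$ put $\beta^\Gamma(g)=\sum_{\gamma\in\Gamma}\beta(\gamma g)$. Then $\beta^{\Gamma_n}\to\beta^\Gamma$ locally uniformly. Each of these functions attains its supremum on the support of $\beta$. So any probability measures $\mu_n$ on $X_n=\Gamma_n\backslash G$ satisfy
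$$\limsup_n\int\beta\,d\tilde\mu_n\le\sup\beta^\Gamma.\tag{2}$$
Applying this to surface measures with normal sets $\mathcal Q_n$ and areas $A_n$ gives
$$\#(\mathcal Q_n\cap W)\le C_WA_n\quad\text{for compact }W\subset G/H,\tag{3}$$
with $C_W$ independent of $n$. Finally, for small $\varepsilon$ the point $o$ is $\varepsilon$-thick for all large $n$. So for each $\varepsilon$ one compact subset of $G$ covers all the sets $X_{n,\varepsilon}$.

**Proposition 2.2.** *If $\Gamma_n\to\Gamma$ and $\mu_n$ are surface measures on $X_n$ with areas $A_n\to\infty$, then $\tilde\mu_n\to\tilde m$ vaguely on $G$.*

*Proof.* By (2) we may pass to a subsequence with a limit $\tilde\mu$. It is the lift of an $H$-invariant measure $\mu$ on $X$ of mass at most $1$. Choose $\beta$ with $\beta^\Gamma\le1$, and with $\beta^\Gamma=1$ on a compact set covering every $X_{n,\varepsilon}$. Lemma 2.1(a) gives $\int\beta\,d\tilde\mu\ge1-C\varepsilon^{1/2}$. So $\mu(X)=1$.

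By Ratner's theorem [Ra], $\mu$ is a convex combination of $m$ and of measures on countably many closed $H$-orbits. It remains to show that $\tilde\mu(g_0H)=0$ for every $g_0$.

Suppose not. By (3) we may assume that $(2A_n)^{-1}\sum_{q\in\mathcal Q_n}\delta_q$ converges. The limit has an atom at $q_0=g_0\mathbf e$, of mass $c>0$. Choose $\varepsilon$ and a bounded open neighbourhood $B$ of $g_0$ that embeds in $X_{n,\varepsilon}$ for large $n$. Put $c'=\tilde\mu(B\cap g_0H)>0$.

Fix $\delta$. The open set $B_\delta=\{g\in B:|g^{-1}q_0-\mathbf e|<\delta/2\}$ contains $B\cap g_0H$, so $\liminf\tilde\mu_n(B_\delta)\ge c'$. For large $n$, at least $cA_n$ vectors $q\in\mathcal Q_n$ satisfy $|g^{-1}(q-q_0)|<\delta/2$ for all $g\in B$. So the function $N_\delta$ of $\mathcal Q_n$ is at least $cA_n-1$ on $B_\delta$. Lemma 2.1(b) and (3) now give
$$cc'\le\liminf_n A_n^{-1}\int_{X_{n,\varepsilon}}N_\delta\,d\mu_n\le C'\delta^{1/2},$$
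with $C'$ independent of $\delta$. This is false for small $\delta$. ∎

## 3. An inequality at every place

After a conjugation, assume that $o$ has trivial stabilizer in $\Gamma$. Let $F$ be the Dirichlet polyhedron at $o$. Choose a $\Gamma$-equivariant Borel map $\kappa:\mathbb H^3\to\Gamma$ with $y\in\kappa(y)F$. It is left undefined on the axes of elliptic elements, which are null for all measures considered here.

Let $\mu$ be an $H$-invariant probability measure on $X$. Choose $\Gamma g$ according to $\mu$, and choose $\theta_1,\dots,\theta_4$ independently and uniformly. Let $\lambda_{\mu,t}$ be the law of
$$\big(\kappa(go)^{-1}\kappa(gk_{\theta_i}a_to)\big)_{i=1}^4\in\Gamma^4 .$$

Let $K$ be a field with an absolute value. Write $\|\cdot\|$ for the largest absolute value of an entry of a vector or matrix, and put $\mathrm{PSL}_2(K)=\mathrm{SL}_2(K)/\{\pm I\}$. Given $\rho_1,\rho_2:\Gamma\to\mathrm{PSL}_2(K)$, call $(\gamma_1,\dots,\gamma_4)$ *slow* if some nonzero $2\times2$ matrix $w$ over $K$ satisfies
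$$\|\rho_2(\gamma_i)^{-1}w\,\rho_1(\gamma_i)\|\le\|w\|\qquad(i=1,\dots,4).$$

**Lemma 3.1.** *Give $\mathbb C$ any absolute value, archimedean or not. Fix $c\in G$. Let $\rho_1(\gamma)=c\gamma c^{-1}$, and let $\rho_2$ be its complex conjugate. Then every surface measure $\mu$ satisfies $\lambda_{\mu,t}(\mathrm{slow})\ge1/16$ for all $t$.*

*Proof.* Put $w(g)=\overline{cg}\,(cg)^{-1}\in\mathrm{SL}_2(\mathbb C)$. Then $w(gh)=w(g)$ for $h\in H$, and $w(\gamma g)=\rho_2(\gamma)w(g)\rho_1(\gamma)^{-1}$. Hence
$$b(g)=\|\rho_2(\kappa(go))^{-1}\,w(g)\,\rho_1(\kappa(go))\|$$
is left $\Gamma$-invariant and right $k_\theta$-invariant. It is Borel on the countably many $H$-cosets that carry $\tilde\mu$.

Right multiplication by $a_tk_\pi$ is an involution preserving $\mu$, and it exchanges $b(g)$ and $b(ga_t)$. So $b(ga_t)\le b(g)$ with probability at least $1/2$. Let $P(g)$ be the proportion of angles $\theta$ with $b(gk_\theta a_t)\le b(g)$. Then $\int P\,d\mu\ge1/2$, so $\int P^4d\mu\ge1/16$ by Jensen's inequality. Choose the representative $g$ with $\kappa(go)=1$. If all four angles satisfy $b(gk_{\theta_i}a_t)\le b(g)$, then $w(g)$ shows that the quadruple is slow. ∎

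## 4. Rigidity over valued fields

Call $\rho:\Gamma\to\mathrm{PSL}_2(K)$ *nondegenerate* if $\operatorname{tr}[\rho(\alpha)^2,\rho(\beta)^2]\ne2$ for some $\alpha,\beta\in\Gamma$. Such a representation has no invariant set of one or two points in $\mathbb P^1(\overline K)$.

**Theorem 4.1.** *Let $K$ be $\mathbb C$, or a complete separable non-archimedean field of any characteristic. Let $\rho_1,\rho_2:\Gamma\to\mathrm{PSL}_2(K)$ be nondegenerate, with $\rho_1$ unbounded. Suppose that $\lambda_{m,t}(\mathrm{slow})\ge1/16$ for all positive integers $t$. Then one of the following holds.*

*(a) $\operatorname{tr}^2\rho_1(\gamma)=\operatorname{tr}^2\rho_2(\gamma)$ for all $\gamma$.*

*(b) $K=\mathbb C$, and $\rho_1$ is conjugate to the inclusion $\Gamma\subset G$ or to its complex conjugate.*

*Proof.* **Step 1: boundary maps.** Let $\rho$ be unbounded and nondegenerate. By Burnside's theorem its image spans the matrix algebra, so its traces are unbounded. It acts on a separable Gromov hyperbolic space with boundary $\mathbb P^1(K)$: either $\mathbb H^3$, or the real tree of closed balls of $K$. An element of large trace is loxodromic. A finite orbit in $\mathbb P^1(K)$ would lie in its pair of fixed points, so there is none. Hence the image contains two loxodromics with disjoint fixed sets.

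There is a fully supported random walk on $\Gamma$ whose Poisson boundary is $S^2$ with the Lebesgue measure class [Fu, BL]. By [MT, Theorem 1.1], a non-elementary random walk on a separable hyperbolic space converges almost surely to the boundary, with non-atomic hitting measure. The limit point factors through the Poisson boundary. We obtain a measurable equivariant map $\xi:S^2\to\mathbb P^1(K)$ with $\xi(z)\ne\xi(z')$ for almost every pair. Let $\hat\xi$ be a measurable lift to vectors of norm one.

We claim the following for almost every $z$. If $\gamma_ko\to z$ within bounded distance of a geodesic ray, then
$$\xi(\gamma_kz')\to\xi(z)\quad\text{and}\quad\|\rho(\gamma_k)\hat\xi(z')\|\to\infty\qquad\text{in measure, as functions of }z'\in S^2.\tag{4}$$
The element $\gamma_k$ carries the visual measure at $o$ to the visual measure at $\gamma_ko$. So the first assertion follows from Fatou's theorem on Poisson integrals, applied to the distances from $\xi$ to a countable dense set.

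For the second, put $A_k=\rho(\gamma_k)$. Then
$$|\det(\hat\xi(\gamma_kz'),\hat\xi(\gamma_kz''))|=\frac{|\det(\hat\xi(z'),\hat\xi(z''))|}{\|A_k\hat\xi(z')\|\,\|A_k\hat\xi(z'')\|}.$$
The left side tends to $0$ in measure, so $\|A_k\|\to\infty$. A largest row of $A_k$ gives a unit vector $y_k$ with $\|A_kx\|\ge\|A_k\|\,|\det(x,y_k)|$ for all $x$. If unit vectors $x,x'$ both satisfy $|\det(\cdot,y_k)|<r$, then $|\det(x,x')|<2r$. By non-atomicity, the measure of $\{|\det(\hat\xi,y_k)|<r\}$ therefore tends to $0$ with $r$, uniformly in $k$. This proves (4).

**Step 2: a positive measure set of quadruples.** Choose a compact $F_0\subset F$ containing all but $1/128$ of the volume of $F$. For each $t$, with probability at least $1/32$, the random quadruple is slow and all four points $gk_{\theta_i}a_to$ lie in $\Gamma F_0$. So with positive probability this happens for infinitely many $t$.

Take $g$ with $\kappa(go)=1$, and let $z_1,\dots,z_4$ be the endpoints of the four rays. They lie on a circle. Their law is absolutely continuous on the 7-dimensional manifold of concyclic quadruples. So for a positive measure set of concyclic quadruples there are sequences $\gamma_{i,k}o\to z_i$ as in (4), and matrices $w_k$ of norm one, with
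$$\|\rho_2(\gamma_{i,k})^{-1}w_k\,\rho_1(\gamma_{i,k})\|\le1 .$$

Let $\xi_1$ be the boundary map of $\rho_1$. If $\rho_2$ were bounded, then $w_k\rho_1(\gamma_{i,k})$ would be bounded, and (4) would give $w_k\hat\xi_1(z_i)\to0$. Since $\xi_1(z_1)\neq\xi_1(z_2)$ almost surely, this would force $w_k\to0$. So $\rho_2$ is unbounded and has a boundary map $\xi_2$.

For unit vectors $x_1,x_2$ we have
$$|\det(w_k\rho_1(\gamma_{i,k})x_1,\ \rho_2(\gamma_{i,k})x_2)|\le4 .$$
Take $x_j=\hat\xi_j(z')$ and apply (4) to both representations. We get
$$\det(w_k\hat\xi_1(z_i),\hat\xi_2(z_i))\to0\qquad(i=1,\dots,4).$$
Since $\|w_k\|=1$, these four linear functionals of $w$ are dependent. So they all vanish at some $w\ne0$. Almost surely the $\xi_1(z_i)$ are distinct, and so are the $\xi_2(z_i)$. A matrix of rank one could then satisfy at most two of the four equations. Thus $w$ is invertible, and $w\xi_1(z_i)=\xi_2(z_i)$ for all $i$.

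**Step 3: almost every circle.** A *patch* of a circle $C$ is a set of positive length of the form $\{z\in C:\xi_2(z)=w\xi_1(z)\}$, with $w\in\mathrm{PGL}_2(K)$. Three points determine $w$. So Step 2 and Fubini's theorem show that a positive measure set of circles have a patch. On almost every circle $\xi_1$ has null fibres, and then patches belonging to different $w$ meet in null sets.

Consider the space of triples $(C,z,z')$ with $z\ne z'$ in $C$. It is a homogeneous space of $G$ with noncompact stabilizer, so $\Gamma$ acts ergodically on it by Moore's theorem. The set of triples for which $z$ and $z'$ lie in a common patch is analytic, hence measurable. It is $\Gamma$-invariant and has positive measure, so it is conull. Hence almost every circle has a patch of full length.

Put
$$r=\frac{(z_1-z_2)(z_3-z_4)}{(z_2-z_3)(z_4-z_1)},$$
and let $r_j$ be the same cross-ratio of the points $\xi_j(z_i)$. We have shown that $r_1=r_2$ for almost every concyclic quadruple.

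**Step 4: a functional equation.** Define a symmetric function, almost everywhere $K^\times$-valued, by
$$\Phi(z,z')=\frac{\det(\hat\xi_1(z),\hat\xi_1(z'))}{\det(\hat\xi_2(z),\hat\xi_2(z'))}.$$
By Step 3, almost every concyclic quadruple satisfies
$$\Phi(z_1,z_2)\Phi(z_3,z_4)=\Phi(z_2,z_3)\Phi(z_4,z_1).\tag{5}$$
By Fubini's theorem, choose a coordinate on $S^2$ in which (5) also holds almost everywhere with $z_1=\infty$. Put
$$f(z,z')=\frac{\Phi(z,z')}{\Phi(\infty,z)\Phi(\infty,z')} .$$
Then $f$ is symmetric and satisfies (5). The case $z_1=\infty$ says that $f(z_3,z_4)=f(z_2,z_3)$ for almost every collinear triple. So almost everywhere $f(z,z')=f(\ell)$ depends only on the line $\ell$ through $z$ and $z'$.

A generic quadrilateral is smoothly parametrized by its four side lines $\ell_i=z_iz_{i+1}$. Let $\vartheta_i\in\mathbb R/\pi\mathbb Z$ be their directions. Then $\arg r=\vartheta_1+\vartheta_3-\vartheta_2-\vartheta_4$, and the vertices are concyclic exactly when this vanishes. Therefore
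$$f(\ell_1)f(\ell_3)=f(\ell_2)f(\ell_4)$$
for almost every four lines with $\vartheta_1+\vartheta_3=\vartheta_2+\vartheta_4$.

We can translate $\ell_4$ while keeping the other lines fixed. So $f$ depends only on direction. The equation then says that, for almost every $\alpha$, the ratio $f(\vartheta+\alpha)/f(\vartheta)$ is almost everywhere a constant $\chi(\alpha)$. The set of such $\alpha$ is a conull subgroup, hence the whole circle. Translation is continuous in measure, so $\chi:\mathbb R/\pi\mathbb Z\to K^\times$ is a continuous homomorphism. Also $f$ is a constant multiple of $\chi$. It follows that for almost every quadruple in $(S^2)^4$, concyclic or not,
$$r_1/r_2=\chi(\arg r).\tag{6}$$

**Step 5: conclusion.** Suppose that $\chi$ is trivial. This is automatic when $K$ is non-archimedean, since $K^\times$ is then totally disconnected. Fixing three generic points in (6) gives $\xi_2=w\xi_1$ almost everywhere, for a single $w\in\mathrm{PGL}_2(K)$. By equivariance $\rho_2=w\rho_1w^{-1}$, so (a) holds.

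Otherwise $K=\mathbb C$. Exchanging $z_2$ and $z_3$ in (6) gives $(1-r_1)/(1-r_2)=\chi(\arg(1-r))$. Put $x=\chi(\arg r)$ and $y=\chi(\arg(1-r))$. These differ almost everywhere, so
$$r_1=\frac{x(1-y)}{x-y}$$
is a function of $r$ alone. For each $g\in G$, the maps $\xi_1\circ g$ and $\xi_1$ therefore have the same cross-ratios. So $\xi_1\circ g=\tilde\rho(g)\xi_1$ almost everywhere, for a unique $\tilde\rho(g)\in G$. The map $\tilde\rho$ is a measurable, hence continuous, homomorphism extending $\rho_1$. A nontrivial continuous endomorphism of $G$ is inner up to complex conjugation. This gives (b). ∎

## 5. Proof of Theorem A

We recall Breuillard's theorem. Let $\Sigma$ be a finite subset of $\mathrm{SL}_2(k)$, where $k$ is a number field. For a place $v$, let $\|\Sigma\|_v$ be the largest operator norm of an element of $\Sigma$. We use the Euclidean norm at archimedean places and the maximum norm at the others. Let $R_v=\inf_j\|\Sigma^j\|_v^{1/j}\ge1$ be the joint spectral radius. With the usual weights $\nu_v=[k_v:\mathbb Q_v]/[k:\mathbb Q]$, put
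$$h(\Sigma)=\sum_v\nu_v\log^+\|\Sigma\|_v,\qquad\hat h(\Sigma)=\sum_v\nu_v\log R_v .$$

**Height gap** [Br, Proposition 1.1 and Theorem 1.2]. *There are absolute constants $\varepsilon_1,C_1>0$ with the following property. If $\Sigma$ generates a Zariski dense subgroup of $\mathrm{SL}_2$, then $\hat h(\Sigma)\ge\varepsilon_1$, and after conjugation over $\overline{\mathbb Q}$ we have $h(\Sigma)\le C_1\hat h(\Sigma)$.*

**Theorem 5.1.** *If $\Gamma_n\to\Gamma$ and (1) holds, then $\limsup_n\mathcal A(\Gamma_n\backslash\mathbb H^3)<\infty$.*

*Proof.* Suppose not. After passing to a subsequence, there are surface measures $\mu_n$ with areas $A_n\to\infty$.

**Choice of places.** Fix a finite symmetric generating set $S$ of $\Gamma$. Every lattice in $G$ is conjugate to one with algebraic entries [MR, §3.1]. Choose $c_n\in G$ so that the set $\Sigma_n\subset\mathrm{SL}_2(\mathbb C)$ of all lifts of $c_n\varphi_n(S)c_n^{-1}$ is algebraic and satisfies $h(\Sigma_n)\le C_1\hat h(\Sigma_n)$. Put $\rho_{1,n}=c_n\varphi_nc_n^{-1}$ and $\rho_{2,n}=\overline{\rho_{1,n}}$.

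Choose $\alpha,\beta,\zeta\in\Gamma$ with $\operatorname{tr}[\alpha^2,\beta^2]\ne2$ and $\operatorname{tr}^2\zeta\notin\mathbb R$. Define
$$D_n=\big(\operatorname{tr}^2\rho_{1,n}(\varpi)-4\big)\big(\operatorname{tr}^2\rho_{1,n}(\zeta)-\operatorname{tr}^2\rho_{2,n}(\zeta)\big)\prod_{j=1}^2\big(\operatorname{tr}[\rho_{j,n}(\alpha)^2,\rho_{j,n}(\beta)^2]-2\big).$$
By (1) and convergence, $D_n\ne0$ for large $n$. It is a fixed integer polynomial in the entries of $\Sigma_n$ and $\overline{\Sigma_n}$. So its Weil height satisfies $h(1/D_n)=h(D_n)=O(h(\Sigma_n)+1)$.

Work in a number field containing all these entries, and put
$$B_v=\log^+\|\Sigma_n\|_v+\log^+\|\overline{\Sigma_n}\|_v+\log^+|1/D_n|_v+\mathbf 1_{v\text{ archimedean}} .$$
By the height gap there is $C_2$, independent of $n$, with
$$\sum_v\nu_vB_v=2h(\Sigma_n)+h(D_n)+1<C_2\hat h(\Sigma_n)=C_2\sum_v\nu_v\log R_v .$$
So there is a place $v_n$ such that $s_n=\log R_{v_n}$ satisfies
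$$B_{v_n}<C_2s_n .\tag{7}$$
In particular $s_n>0$, and $s_n>1/C_2$ if $v_n$ is archimedean. Extend $v_n$ to an absolute value $|\cdot|_n$ on $\mathbb C$. In the archimedean case we do this by composing the usual absolute value with a field automorphism of $\mathbb C$.

**The limit field.** Pass to a subsequence on which one of the following holds, and define exponents $d_n$ accordingly.

- All $v_n$ are archimedean and $s_n$ is bounded. Put $d_n=1$.
- All $v_n$ are archimedean and $s_n\to\infty$. Put $d_n=1/s_n$.
- All $v_n$ are non-archimedean. Put $d_n=1/s_n$.

In each case $d_ns_n$ lies between two positive constants.

Fix a nonprincipal ultrafilter $\omega$, and put $|(x_n)|=\lim_\omega|x_n|_n^{d_n}$. The sequences of finite absolute value, modulo those of absolute value zero, form a valued field $K$. In the first case $K\cong\mathbb C$. In the other cases $K$ is non-archimedean; in the second, this holds because $2^{d_n}\to1$.

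By (7), the entries of the generators have finite absolute value. So the $\rho_{j,n}$ define representations $\rho_1,\rho_2:\Gamma\to\mathrm{PSL}_2(K)$. The inequality $\|\Sigma_n^j\|_{v_n}\ge e^{js_n}$ passes to the limit for each $j$, so $\rho_1$ is unbounded. By (7) again, $(D_n)$ is nonzero in $K$, and so is each of its factors. Thus $\rho_1$ and $\rho_2$ are nondegenerate, and
$$\operatorname{tr}^2\rho_1(\zeta)\ne\operatorname{tr}^2\rho_2(\zeta),\qquad\operatorname{tr}^2\rho_1(\varpi)\ne4 .\tag{8}$$

**The limit inequality.** Let $E\subset\Gamma^4$ be a finite set of quadruples that are not slow for $(\rho_1,\rho_2)$. For $\omega$-almost every $n$, none of them is slow for $(\rho_{1,n},\rho_{2,n})$, since witnesses of norm one would give a witness over $K$. Lemma 3.1 gives $\lambda_{\mu_n,t}(\varphi_nE)\le15/16$ for these $n$.

Let $\kappa_n$ be the map $\kappa$ for $\Gamma_n$. On any compact subset of the interior of $\gamma F$, we have $\kappa_n=\varphi_n(\gamma)$ for large $n$. The boundaries of the tiles have volume zero. So Proposition 2.2 gives
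$$\lambda_{m,t}(E)\le\liminf_n\lambda_{\mu_n,t}(\varphi_nE)\le15/16 .$$
Since $E$ was arbitrary, $\lambda_{m,t}(\mathrm{slow})\ge1/16$ for every $t$.

If $K$ is non-archimedean, replace it by the completion of a countable subfield containing the entries of $\rho_1$, of $\rho_2$, and of one witness for each slow quadruple. Theorem 4.1 now applies, and both of its conclusions contradict (8). ∎

*Proof of Theorem A.* Suppose that $M_n$ are non-arithmetic, with bounded volume and $\mathcal A(M_n)\to\infty$. Each $\mathcal A(M_n)$ is finite by [BFMS], so we may assume that the $M_n$ are pairwise non-isometric. A subsequence converges and satisfies (1). This contradicts Theorem 5.1. ∎

## 6. Dehn filling

**Lemma 6.1.** *Let $\Gamma_n\to\Gamma$, and let $P_n$ be a plane defining a geodesic surface for $\Gamma_n$ of area at most $A$. After translating $P_n$ by $\Gamma_n$ and passing to a subsequence, $P_n$ converges to a plane $P$ defining a geodesic surface for $\Gamma$, and $\varphi_n(\Gamma_P)$ preserves $P_n$.*

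*Proof.* By Lemma 2.1(a) each surface meets a fixed thick part. So we may assume that all $P_n$ meet a fixed ball, and that $P_n\to P$. Distinct planes $\gamma P$ are limits of distinct planes $\varphi_n(\gamma)P_n$. By (2), the sum of $\int\beta\,d\mathrm{Haar}_q$ over the normals $q$ of $\Gamma P$ is at most $2A\sup\beta^\Gamma$. So $\Delta=\Gamma_P$ has coarea at most $A$, and is finitely generated.

Fix a compact neighbourhood of $P$ in the space of planes. By (3) it contains at most $N$ planes of $\Gamma_nP_n$, with $N$ independent of $n$. For large $n$ it contains $\varphi_n(\delta)P_n$ for every $\delta\in\Delta$ of word length at most $N$. A connected graph in which a ball of radius $N$ has at most $N$ vertices equals that ball. So the orbit $\varphi_n(\Delta)P_n$ has at most $N$ elements.

Let $\Delta'$ be the intersection of all subgroups of $\Delta$ of index at most $N$. It has finite index, and $\varphi_n(\Delta')$ preserves each plane of this orbit. For large $n$ this group contains two loxodromics with disjoint fixed sets, so it preserves at most one plane. The orbit is therefore $\{P_n\}$. ∎

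Now let $M$ be a manifold with a chosen cusp. We use the following facts from [Th, NZ].

- The representations $\varphi_u$ depend holomorphically on $u$, and their characters lie on an algebraic curve.
- A basis of the cusp group has complex lengths $u$ and $v(u)$, where $v$ is holomorphic, $v(0)=0$ and $v'(0)\notin\mathbb R$.
- For all but finitely many slopes, the holonomy of $M(p/q)$ is $\varphi_u$ at a point $u_{p/q}$ satisfying $pu+qv=2\pi i$. These points tend to $0$.

We also use a theorem of Maurin [Ma], extended to complex curves in [BMZ]: *an irreducible curve in $(\mathbb C^\times)^d$ that lies in no proper algebraic subgroup has only finitely many points satisfying two independent multiplicative relations.*

**Lemma 6.2.** *If $T(u)=\operatorname{tr}^2\varphi_u(\delta)$ is real at $u_{p/q}$ for infinitely many slopes, then $T$ is constant.*

*Proof.* Suppose that $T$ is not constant. Near $0$, the set where $T$ is real is a finite union of real-analytic arcs through $0$. One arc contains infinitely many $u_{p/q}$. On it write $u=u_1+iu_2$ and $v=v_1+iv_2$, with real-valued analytic functions $u_j,v_j$.

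The functions $e^u,e^v$ are algebraic over $\mathbb C(T)$. On the arc $\overline T=T$, so their complex conjugates are algebraic over $\mathbb C(T)$ too. Hence so are $e^{u_1},e^{v_1},e^{iu_2},e^{iv_2}$.

At $u_{p/q}$ we have
$$pu_1+qv_1=0,\qquad pu_2+qv_2=2\pi .\tag{9}$$
Since $v/u$ is not real, $(u_1,v_1)\ne(0,0)$ there. So $(u_1,v_1)$ determines the slope. In particular the functions $u_1,v_1$ are linearly independent over $\mathbb Q$ on the arc, because a relation would allow only one slope.

Let $f_1,\dots,f_l$, with $l\in\{1,2\}$, be a basis of the group of functions $\mathbb Zu_2+\mathbb Zv_2$. Map the arc to $(\mathbb C^\times)^{2+l}$ by
$$(e^{u_1},e^{v_1},e^{if_1},\dots,e^{if_l}).$$
The Zariski closure of the image is an irreducible curve. A character that is trivial on it gives an integer relation $au_1+bv_1+i\sum c_jf_j=0$, since all these functions vanish at $u=0$. Taking real and imaginary parts shows that the relation is trivial. So the curve lies in no proper algebraic subgroup.

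By (9), each filling point satisfies a nontrivial multiplicative relation in the first two coordinates, and another in the last $l$ coordinates. Different slopes give different points. This contradicts Maurin's theorem. ∎

*Proof of Theorem B.* By Theorem 5.1 there is $A$ with $\mathcal A(M(p/q))\le A$ for all but finitely many slopes. Take any sequence of distinct slopes, with holonomies $\varphi_n:\Gamma\to\Gamma_n$.

Let $P$ be persistent. Then $\varphi_n|_{\Gamma_P}$ is conjugation by some $g_n$. Considering three attracting fixed points shows that $g_n\to1$. The plane $g_nP$ defines a geodesic surface of the filling.

*Persistent surfaces stay distinct and keep their isometry types.* Let $P'$ also be persistent, with conjugating elements $g_n'$. Suppose that $\gamma_n\in\Gamma_n$ carries $g_nP$ to $g_n'P'$. Fix $x\in P$. The injectivity radius of $\Gamma_n$ is bounded below at $g_nx$, and hence at $\gamma_ng_nx$. So the points $g_n'^{-1}\gamma_ng_nx$ project to a fixed compact subset of $\Gamma_{P'}\backslash P'$. Thus there are $\delta_n\in\Gamma_{P'}$ for which $\varphi_n(\delta_n)\gamma_n$ is bounded. Along a subsequence it equals $\varphi_n(\gamma)$ for a fixed $\gamma\in\Gamma$, and in the limit $\gamma P=P'$.

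So distinct persistent surfaces remain distinct for large $n$. Taking $P'=P$ shows that the stabilizer of $g_nP$ in $\Gamma_n$ is exactly $g_n\Gamma_Pg_n^{-1}$ for large $n$. Any finite set of persistent surfaces therefore has total area at most $A$, so there are finitely many in all.

*There are no other surfaces.* Suppose that infinitely many fillings contain another surface. Apply Lemma 6.1 to these, obtaining $P_n\to P$. For each $\delta\in\Gamma_P$, the element $\varphi_n(\delta)$ preserves a plane, so $\operatorname{tr}^2\varphi_n(\delta)$ is real. By Lemma 6.2 the character of $\varphi_u|_{\Gamma_P}$ is constant. This representation is irreducible, so $P$ is persistent. The only plane preserved by $\varphi_n(\Gamma_P)$ is $g_nP$. Hence $P_n=g_nP$, a contradiction. ∎

*Proof of Corollary C.* (1) Up to orientation, the twist knot complements are fillings of one cusp of the Whitehead link complement. By Theorem B, all but finitely many fillings of this cusp have the same number of geodesic surfaces. By [LP], that number is one for infinitely many of them.

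(2) By Riley [Ri], the nonabelian $\mathrm{SL}_2(\mathbb C)$-representations of a two-bridge knot group are parametrized by a plane curve $R(x,y)=0$. Here $x$ is an eigenvalue of the two meridian generators, and the leading coefficient of $R$ in $y$ is a unit of $\mathbb Z[x^{\pm1}]$. So the component containing the deformation $\varphi_u$ has a point with $x=i$. At that point the image in $G$ is generated by two involutions, so all squares lie in one cyclic group. Hence $\operatorname{tr}[\delta^2,\delta'^2]=2$ there for all $\delta,\delta'$. For $\delta,\delta'$ in a persistent surface group this trace is constant on the component, and for some pair it differs from $2$. So there is no persistent surface, and Theorem B applies.

(3) Otherwise there is a sequence of fillings, converging to the given manifold, each containing a geodesic surface. Theorem 5.1 bounds the areas, and Lemma 6.1 produces a geodesic surface in the limit. ∎

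## 7. Proof of Theorem D

Let $\Gamma$ be non-arithmetic, with Dirichlet polyhedron $F$. Let $\rho_1$ be the inclusion and $\rho_2$ its complex conjugate. Both are defined over a number field $k$.

**Step 1: a test function.** We find a computable $f\in C_c(X)$, with $0\le f\le1$, such that
$$m(f)>15/16,\qquad\mu(f)\le15/16\ \text{ for every surface measure }\mu.\tag{10}$$

By the arithmeticity criterion [MR, Theorem 8.3.2], one of two things happens. Either some trace is not an algebraic integer, or $\rho_1$ is unbounded under an embedding $k\to\mathbb C$ whose restriction to $\mathbb Q(\operatorname{tr}^2\Gamma)$ is neither the identity nor complex conjugation. Either way, there is a place $v$ at which $\rho_1$ is unbounded and both conclusions of Theorem 4.1 fail. So for some integer $t$ there is a finite set $E$ of quadruples, none slow at $v$, with $\lambda_{m,t}(E)>15/16$.

Slowness is decidable. At an archimedean place this follows from Tarski's theorem. At a finite place, put the linear map $w\mapsto(\rho_2(\gamma_i)^{-1}w\rho_1(\gamma_i))_i$ in Smith normal form over the valuation ring. The quadruple is slow exactly when some diagonal entry has absolute value at most $1$. This criterion is unchanged by extending the valued field.

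Put $\chi_j(y)=\min\{1,\ j\cdot d(y,\mathbb H^3\setminus(F\cap B(o,j)))\}$. For $go\in F$ define
$$f(\Gamma g)=\chi_j(go)\sum_{(\gamma_i)\in E}\ \prod_{i=1}^4\frac1{2\pi}\int_0^{2\pi}\chi_j(\gamma_i^{-1}gk_\theta a_to)\,d\theta .$$
By Lemma 3.1, every surface measure has $\mu(f)\le\lambda_{\mu,t}(E)\le15/16$. Also $m(f)\to\lambda_{m,t}(E)$ as $j\to\infty$. The number $m(f)$ is computable to any precision. So a search over $(v,t,E,j)$ finds $f$ satisfying (10), together with a rational $\eta>0$ such that $m(f)>15/16+3\eta$.

**Step 2: enumeration.** A plane defines a geodesic surface exactly when only finitely many of its translates meet $F$. Such a plane has algebraic coordinates, since its boundary circle passes through three fixed points of elements of $\Gamma$. Starting from a plane that meets $F$, apply face pairings repeatedly, keeping the images that meet $F$. This produces all translates meeting $F$, and terminates when there are finitely many. Running this process on all algebraic planes in parallel eventually finds every geodesic surface. By [BFMS] the list is complete after finitely many steps. It remains to recognize when this has happened.

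**Step 3: certifying completeness.** Let $\mathcal Q$ be the set of normals of the surfaces in a finite list. For any $\varepsilon$, we can compute a ball in $G$ covering $X_{c_0\varepsilon}$, and a bound for $N_1$ on it. By Lemma 2.1 we can therefore compute $\varepsilon$ and $\delta$ such that the compact set
$$\Omega=\{\Gamma g\in X_\varepsilon:|g^{-1}q-\mathbf e|\ge\delta\text{ for all }q\in\mathcal Q\}$$
has $\mu_S(\Omega)\ge1-2\eta$ for the measure $\mu_S$ of every surface $S$ missing from the list.

Search for a rational convex combination $f^*$ of translates $x\mapsto f(xh)$, with $h\in\mathrm{PSL}_2(\mathbb Q)$, such that
$$f^*>m(f)-\eta\quad\text{on }\Omega.\tag{11}$$
When (11) holds, it can be verified in finite time. By compactness, the ball is then covered by finitely many small boxes, on each of which interval arithmetic shows either that the inequality holds or that the box misses $\Omega$.

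If the search succeeds, the list is complete. Indeed, a missing surface would have
$$\mu_S(f)=\mu_S(f^*)\ge(1-2\eta)(m(f)-\eta)>15/16,$$
contrary to (10).

Conversely, suppose that the list is complete. Then no point of $\Omega$ lies on the $H$-orbit of a geodesic surface. If no $f^*$ exists, the Hahn–Banach theorem gives a probability measure $\sigma$ on $\Omega$ with
$$\int f(xh)\,d\sigma(x)\le m(f)-\eta\qquad\text{for all }h\in H.\tag{12}$$
By Ratner's equidistribution theorem [Ra], the orbit $\{\Gamma gu_s\}$ equidistributes in $X$ except possibly in two cases. In the first, the centre of the horocycle is a parabolic fixed point. In the second, the boundary circle of the plane of $g$ equals the circle of a geodesic surface, or is tangent to one at that centre. So for each $x\in\Omega$, the orbit $\{xk_\theta u_s\}$ equidistributes for all but countably many $\theta$. Average (12) over $h=k_\theta u_s$ with $0\le s\le L$, and let $L\to\infty$. This gives $m(f)\le m(f)-\eta$, which is false. So the search succeeds.

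Run Step 2, and in parallel run Step 3 on every list it produces, including the empty list. The procedure halts and outputs all geodesic surfaces. ∎
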